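\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}\ }
\def\Rr{\mathbb{R}}
\def\Zz{\mathbb{Z}}
\def\Pp{\mathbb{P}}
\def\Ee{\mathbb{E}}
\def\dd{\mathrm{d}}
\def\ee{\mathrm{e}}
\def\eps{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Ergodicity of the Rayleigh gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a ball moving freely through an infinite ideal gas in equilibrium is a Kolmogorov system, and so is ergodic and mixing.
This holds for every mass and density in dimension $d\ge2$, and on the line whenever the ball is heavier than the atoms.
In dimension $d\ge3$ the system is Bernoulli.
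Earlier results of this kind need a wall or a barrier that holds the ball in place.
The proof resembles the splitting method used by Beck, Chen and Yang for cube-covering systems.
\end{abstract}

\maketitle

\section{A molecule in an ideal gas}\label{sec1}

Our argument resembles the splitting method, which Beck, Chen and Yang \cite{BCY} apply to geodesic flow on flat $3$-manifolds with barriers,
but concerns a mechanical system with infinitely many particles.

Fill $\Rr^d$ with point particles of unit mass, called \textit{atoms}, which do not interact with one another.
Among them place a ball of radius $R>0$ and mass $M>0$, called the \textit{molecule}.
Every particle keeps its velocity until an atom meets the molecule, and the collision is then elastic.
If $V$ and $v$ are the velocities of the molecule and the atom, and $n$ is the unit vector from the center of the molecule to the atom,
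then the new velocities are
\begin{equation}\label{eq1.1}
V'=V+\frac{2((v-V)\cdot n)}{M+1}\,n,
\qquad
v'=v-\frac{2M((v-V)\cdot n)}{M+1}\,n.
\end{equation}
This is the \textit{Rayleigh gas}, a classical mechanical model of Brownian motion.

We observe the system from the molecule.
A \textit{state} is a pair $x=(V,\omega)$, where $V$ is the velocity of the molecule and $\omega$ is a locally finite subset of
\[
E=\{(q,v)\in\Rr^d\times\Rr^d:|q|>R\}.
\]
Here $q$ is the position of an atom relative to the center of the molecule, and $v$ is its velocity in a fixed frame.
For $r>R$, the \textit{$r$-view} of the state consists of $V$ and the atoms with $|q|\le r$.

Fix a density $\rho>0$, and choose the unit of time so that the temperature is~$1$.
Under the equilibrium measure $\mu$, the velocity $V$ is Gaussian with mean $0$ and covariance $M^{-1}I$,
and $\omega$ is an independent Poisson process on $E$ with intensity
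\[
\dd\nu=\rho(2\pi)^{-d/2}\ee^{-|v|^2/2}\,\dd q\,\dd v.
\]
The motion defines a flow $S_t$ that preserves~$\mu$.
Is this flow ergodic?

Without the molecule, the answer goes back to Volkovysskii and Sinai \cite{VS}.
With the molecule, the obstacle is memory.
An atom that has collided once may be met again after an arbitrarily long time, so the velocity of the molecule is not a Markov process.

The closest earlier results control this memory by holding the molecule in place.
Goldstein, Lebowitz and Ravishankar \cite{GLR} confine it to an interval by walls that the atoms can cross, and obtain a Bernoulli flow.
Erd\H{o}s and Tuyen \cite{ET} do the same in higher dimensions.
For a gas on a half-line with a reflecting wall, the Kolmogorov property is due to Boldrighini, Pellegrinotti, Presutti, Sinai and Soloveichik \cite{BPPSS},
and the Bernoulli property to Boldrighini, De Masi, Nogueira and Presutti \cite{BDNP}.

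For the free molecule, Holley \cite{Holley} and D\"urr, Goldstein and Lebowitz \cite{DGL} derive the Ornstein--Uhlenbeck process in a limit of large mass.
At fixed mass on the line, Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST} bound the fluctuations of its position.
We know of no earlier proof of ergodicity for the free molecule in any dimension,
leaving aside the case $d=M=1$, where a collision merely exchanges two labels.

\begin{theorem}\label{thm1}
Suppose that $d\ge2$ and $M>0$, or that $d=1$ and $M>1$.
Then for all $R,\rho>0$ and every $t\ne0$, the map $S_t$ is a Kolmogorov automorphism with respect to~$\mu$.
In particular, it is ergodic and mixing of all orders.
\end{theorem}

As a consequence, the system returns to equilibrium.
Write $V(t)$ for the velocity of the molecule at time $t$, and $Q(t)=\int_0^tV(s)\,\dd s$ for its displacement.

\begin{theorem}\label{thm2}
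Under the hypotheses of Theorem~\ref{thm1}, let $h$ be any probability density with respect to~$\mu$.
Then for every bounded measurable function~$F$,
\[
\lim_{t\to\infty}\int(F\circ S_t)\,h\,\dd\mu=\int F\,\dd\mu.
\]
Furthermore, $\int V(0)\cdot V(t)\,\dd\mu\to0$ as $t\to\infty$, and $Q(t)/t\to0$ almost surely.
\end{theorem}

Can one say more?
For $r>R$ and $g>0$, consider the record of the $r$-views at all times $t\le0$, and the record of the $r$-views at all times $t\ge g$.
Let $\beta_r(g)$ be the total variation distance between their joint law and the product of their laws.
We normalize it so that $\beta_r(g)=1$ precisely when these two measures are mutually singular.

\begin{theorem}\label{thm3}
Suppose that $d\ge3$, and let $M,R,\rho>0$ be arbitrary.
Then $\beta_r(g)\to0$ as $g\to\infty$, for every $r>R$.
For every $t\ne0$, the map $S_t$ is isomorphic to a Bernoulli shift, where infinite entropy is allowed.
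For every initial law that is absolutely continuous with respect to $\mu$,
the law of the whole path $(V(g+t))_{t\ge0}$ converges in total variation to its equilibrium law as $g\to\infty$.
\end{theorem}

Let us explain the resemblance to \cite{BCY}.
There, Lebesgue's density theorem makes an invariant set nearly full or nearly empty on most small squares.
This property travels along a \textit{split-free chain}, that is, for as long as the square moves in one piece.
One split with a long chain on each side then forces different sheets of the covering to behave alike.

Here the role of a small square is played by a pair of states that differ by one or two very fast atoms.
Before these atoms arrive, the two molecules move together, and this is a split-free chain of infinite length.
The split is the collision.
After it the extra atoms escape, and a second infinite chain begins, with a different partner.
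We shall see that such splits let us change the velocity of the molecule at will, and then remove the atoms one by one.

Comparing states with a common past and states with a common future is also the basis of Hopf's argument \cite{Hopf}.
The device of clearing the surroundings of the molecule by chosen incoming atoms appears, for confined molecules, in \cite{GLR,ET}.

We obtain no rate of mixing and no central limit theorem for~$Q(t)$.
We also leave open the Bernoulli property for $d\le2$, and the case of a light molecule on the line.

\section{Preparation for the proof of Theorem~\ref{thm1}}\label{sec2}

When we follow the motion of a state, we place the center of the molecule at the origin at time $0$, unless we say otherwise.
At the instant of a collision we record the outgoing velocities.
We identify a point $z=(q,v)$ with the \textit{line} $t\mapsto q+tv$.
The lines that visit a given bounded region of space-time form a set of finite $\nu$-measure.

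We call a state $x$ \textit{regular} if it has the following three properties.
Only finitely many of its lines visit any bounded region of space-time.
Its motion is defined for all time, and in any bounded time interval there are finitely many contacts with the molecule,
each of them a non-tangential collision with a single atom.
Finally,
\[
\sigma(x)=\sup_{t\ne0}\frac{|Q(t)|}{|t|}<\infty.
\]
The set of regular states is invariant under the flow.
The next lemma is well known, and we include a proof in Section~\ref{sec4}.

\begin{lemma}\label{lem21}
Almost every state is regular, and $S_t$ preserves~$\mu$.
\end{lemma}

We write $\omega+z$ and $x+z$ for the result of adding an atom~$z$, and $\omega-z$ for the result of removing it.
The Mecke formula \cite[Chapter~4]{LP} states that for measurable $h\ge0$,
\begin{equation}\label{eq2.1}
\Ee\sum_{z\in\omega}h(z,\omega-z)=\int_E\Ee\,h(z,\omega)\,\dd\nu(z).
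\end{equation}
Applying it repeatedly, we obtain two facts about any set $X_0$ of states with $\mu(X_0)=1$.

(M1) For almost every $x$ and almost every $(z_1,\ldots,z_k)\in E^k$, the state $x+z_1+\ldots+z_k$ lies in~$X_0$.

(M2) For almost every $x$, every state obtained from $x$ by removing finitely many atoms lies in~$X_0$.

To compare different positions of the molecule in the same gas, let $\eta$ be a Poisson process with intensity $\nu$ on all of $\Rr^d\times\Rr^d$,
and let $V$ be an independent Gaussian vector as above.
For $b\in\Rr^d$ and $t\in\Rr$, put
\[
\eta[b,t]=\{(q+tv-b,v):(q,v)\in\eta\}\cap E.
\]
This is the undisturbed gas as seen from the point $b$ at time~$t$.
Translations and free motion preserve $\nu$, so $(V,\eta[b,t])$ has law~$\mu$.

\begin{lemma}\label{lem22}
Let $f$ be a bounded measurable function of the state, and fix~$t$.
Then $f(V+u,\eta[b,t])$ depends continuously in probability on $(u,b)\in\Rr^d\times\Rr^d$.
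\end{lemma}

\begin{proof}
This is clear if $f$ is a bounded continuous function of $V$ and of finitely many sums $\sum_{z\in\omega}\phi(z)$,
where each $\phi$ is continuous with compact support in~$E$.
Such functions are dense in $L^1(\mu)$.
For bounded $u$, the laws of the states $(V+u,\eta[b,t])$ are uniformly absolutely continuous with respect to $\mu$,
so the assertion passes to the limit.
\end{proof}

\begin{remark}
We need only two facts from entropy theory; see Rokhlin \cite{Rokhlin} or \cite[Chapter~10]{CFS}.
Let $T$ be an automorphism of a standard probability space.
The \textit{tail} of a finite partition $\xi$ is the intersection over $n\ge1$ of the $\sigma$-algebras generated by the partitions $T^{-k}\xi$, $k\ge n$.

(K1) The tail of $\xi$ for $T$ and the tail of $\xi$ for $T^{-1}$ coincide up to null sets.

(K2) If an increasing sequence of finite partitions generates the whole $\sigma$-algebra, and each of them has trivial tail,
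then $T$ and $T^{-1}$ are Kolmogorov automorphisms.
Such automorphisms are mixing of all orders.
\end{remark}

\section{Proof of Theorem~\ref{thm1}}\label{sec3}

\step1
We first set up the split-free chains.
Two regular states are \textit{forward twins} if, for every $r$, their $r$-views agree at all sufficiently large times.
They are \textit{backward twins} if the same holds as $t\to-\infty$.

A \textit{coloring} is a measurable function $f$ of the state with values in $\{0,1\}$.
We call it \textit{coherent} if there is a set $X_f$ of regular states, of full measure,
within which twins of either kind always have the same color.
The flow sends twins to twins.
Hence if $f$ is coherent, then so is $f_t=f\circ S_{-t}$ for every~$t$.

In our setting, martingale convergence takes the place of Lebesgue's density theorem.

\begin{lemma}\label{lem31}
Let $T=S_t$, where $t>0$, and let $\xi$ be a finite partition determined by the $r$-view for some~$r$.
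Then the indicator function of every set $A$ in the tail of $\xi$ is coherent.
\end{lemma}

\begin{proof}
Fix $n$.
The set $A$ is measurable with respect to the partitions $T^{-k}\xi$, $k\ge n$.
By martingale convergence, for large $n'$ it is nearly full or nearly empty on most cells of $T^{-n}\xi\vee\ldots\vee T^{-n'}\xi$.
Thus some union $A_n$ of such cells satisfies $\mu(A\triangle A_n)<2^{-n}$.
By the Borel--Cantelli lemma, $1_{A_n}\to1_A$ on a set of full measure.
If $x$ and $y$ are forward twins in this set, then $1_{A_n}(x)=1_{A_n}(y)$ for all large $n$, and so $1_A(x)=1_A(y)$.
By (K1), the same argument applies to backward twins.
\end{proof}

The views generate the whole $\sigma$-algebra.
By (K2) and Lemma~\ref{lem31}, it therefore suffices to show that every coherent coloring is constant almost everywhere.

\step2
Twins are easy to produce.
The \textit{radial velocity} of an atom $(q,v)$ is $v\cdot q/|q|$.

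\begin{lemma}\label{lem32}
Let $x$ and $x'=x+z_1+\ldots+z_k$ be regular states.
If every $z_i$ has radial velocity greater than $\sigma(x)$, then $x$ and $x'$ are forward twins.
If every $z_i$ has radial velocity less than $-\sigma(x)$, then they are backward twins.
\end{lemma}

\begin{proof}
Let $Q(t)$ be the path of the molecule in~$x$.
In the first case, each added atom $(q,v)$ satisfies
\[
|q+tv-Q(t)|\ge|q|+t\left(\frac{v\cdot q}{|q|}-\sigma(x)\right),
\quad
t\ge0.
\]
So it never touches the molecule for $t\ge0$, and it eventually leaves every $r$-view.
The second case is the same with time reversed.
\end{proof}

\step3
Next we describe the split.
Let $u\in\Rr^d$ and $0<\tau<\eps$.
Consider a system that consists only of the molecule, initially at rest at the origin, and a finite list $\zeta$ of atoms.
We call $\zeta$ a \textit{$(u,\eps)$-kick} of duration $\tau$ if the following three conditions hold.

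(i) There are finitely many contacts during $[0,\tau]$.
Each is a non-tangential collision with a single atom, and none occurs at time $0$ or~$\tau$.

(ii) We have $|Q(t)|<\eps$ for $0\le t\le\tau$, and $|V(\tau)-u|<\eps$.

(iii) Every atom has radial velocity less than $-1/\eps$ at time $0$, and greater than $1/\eps$ at time~$\tau$.

For fixed $\tau$, these conditions are open in~$\zeta$.
The following lemma is proved in Section~\ref{sec4}.
It is the only place where we need $M>1$ on the line.

\begin{lemma}\label{lem33}
Under the hypotheses of Theorem~\ref{thm1}, a $(u,\eps)$-kick exists for every $u\ne0$ and every $\eps>0$.
\end{lemma}

\step4
Let $f$ be coherent.
We show that $f$ does not depend on the velocity of the molecule.

Fix $u\ne0$, let $\eps$ be small, and take a $(u,\eps)$-kick $\zeta$ of duration~$\tau$.
Suppose that it leaves the molecule at the point $p$ with velocity $u'$, and put $a=p-\tau u'$.
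Then $u'\to u$ and $a\to0$ as $\eps\to0$.
Let $\zeta^V$ be obtained from $\zeta$ by adding $V$ to the velocity of each atom, and consider the three random states
\[
x=(V,\eta[0,0]),
\qquad
x'=x+\zeta^V,
\qquad
x''=(V+u',\eta[a,0]).
\]
We think of the molecule of $x''$ as starting from the point~$a$.
Almost surely $x,x''\in X_f$.
The kicks form an open set, so by (M1) and Fubini's theorem we may choose $\zeta$ so that $x'\in X_f$ almost surely as well.

Let $G$ be the event that $|V|\le\eps^{-1/4}$ and that no line of $\eta$ comes within distance $\eps^{1/2}$ of the sphere $|y|=R$ during $[0,\eps]$.
Then $\Pp(G)\to1$ as $\eps\to0$.

Suppose that $G$ holds.
As long as they meet no atom of $\eta$, the centers of the molecules of $x'$ and $x''$ stay within $O(\eps^{3/4})$ of the origin during $[0,\tau]$.
Hence the two states contain the same atoms of $\eta$, and none of these collides during $[0,\tau]$.
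The law \eqref{eq1.1} is unaffected by adding a common velocity to all particles.
So at time $\tau$ both molecules are at $p+\tau V$ with velocity $V+u'$,
and $S_\tau x'$ is the state $S_\tau x''$ with the outgoing atoms of the kick added.

Put $K=\eps^{-1}-\eps^{-1/4}$.
By condition (iii) and Lemma~\ref{lem32}, on the event $G$ the state $x'$ is a backward twin of $x$ if $\sigma(x)<K$,
and a forward twin of $x''$ if $\sigma(S_\tau x'')<K$.
Therefore
\begin{equation}\label{eq3.1}
\Pp(f(x)\ne f(x''))\le1-\Pp(G)+\Pp(\sigma(x)\ge K)+\Pp(\sigma(S_\tau x'')\ge K).
\end{equation}
Now $\mu(\sigma\circ S_\tau\ge K)=\mu(\sigma\ge K)\to0$, and the laws of $x''$ are uniformly absolutely continuous with respect to~$\mu$.
So the right side of \eqref{eq3.1} tends to $0$ as $\eps\to0$.

By Lemma~\ref{lem22}, we conclude that $f(V+u,\omega)=f(V,\omega)$ almost surely.
Since $u$ is arbitrary, Fubini's theorem gives a function $f^*$ such that $f(V,\omega)=f^*(\omega)$ almost everywhere.

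\step5
Step~4 applies equally to $f_t$, and gives a function~$f_t^*$.
Since $f=f_t\circ S_t$, for almost every state we have
\begin{equation}\label{eq3.2}
f^*(\omega)=f_t^*(\omega'),
\quad\text{where}\quad
S_t(V,\omega)=(V',\omega').
\end{equation}

We first use this for free flights.
Fix $t>0$.
For $b\in\Rr^d$, let $N(b,t)$ be the event that $|q+sv-sb/t|>R$ for all $(q,v)\in\eta$ and all $s\in[0,t]$.
On this event, a molecule with velocity $b/t$ reaches $b$ without collision.
Thus \eqref{eq3.2} shows that for almost every~$b$,
\begin{equation}\label{eq3.3}
f^*(\eta[0,0])=f_t^*(\eta[b,t])
\quad\text{almost surely on }N(b,t).
\end{equation}
In fact \eqref{eq3.3} holds for every~$b$.
Indeed, take points $b_j\to b$ for which it holds.
Almost surely on $N(b,t)$, the event $N(b_j,t)$ holds for all large $j$, and Lemma~\ref{lem22} allows us to pass to the limit.

\step6
We now remove the nearest atom.
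Since the velocity of the molecule no longer matters, we may send it at this atom so fast that the atom never returns.
The two-body calculation is in Section~\ref{sec4}.

\begin{lemma}\label{lem34}
For every $z=(q,v)\in E$ there is a constant $c>0$ such that, for every sufficiently small $t>0$,
there is a non-empty open set of velocities $W$ with the following properties.
If the molecule starts from the origin with velocity $W$ and $z$ is the only atom,
then there is exactly one contact during $[0,t]$, a non-tangential collision at an interior time.
The whole molecule stays in the ball $|y|<|q|+t/c$ during $[0,t]$, and the radial velocity of the atom at time $t$ exceeds~$c/t$.
\end{lemma}

We let $t$ run through the values $1,1/2,1/3,\ldots$\,.
Let $\Omega_t$ be the set of configurations $\omega$ such that $(V,\omega)\in X_{f_t}$ and $f_t(V,\omega)=f_t^*(\omega)$ for almost every~$V$.
It has full measure.
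By (M1) and the invariance of $\mu$, almost every $z=(q,v)\in E$ has the following property.
For each of our values of $t$ and almost every $W$,
the configuration $\omega'$ of the state $S_t(W,\eta[0,0]+z)$ almost surely satisfies
\begin{equation}\label{eq3.4}
\omega'\in\Omega_t
\quad\text{and}\quad
f^*(\eta[0,0]+z)=f_t^*(\omega').
\end{equation}
Fix such a point~$z$.
For each small $t$, choose $W$ from the open set in Lemma~\ref{lem34} so that \eqref{eq3.4} holds almost surely.
Let $b$ be the position of the molecule at time $t$ in the two-body motion, and let $z'$ be the atom as seen from the molecule at that time.
Neither depends on~$\eta$.

Let $N_z$ be the event that $\eta$ has no atom in the ball $|y|\le|q|$ at time~$0$.
Let $G_t$ be the event that no line of $\eta$ visits the ball $|y|\le|q|+t/c$ during $[0,t]$.
Then $\Pp(N_z\setminus G_t)\to0$ as $t\to0$.

On $G_t$, we have $\omega'=\eta[b,t]+z'$, and $N(b,t)$ holds because the ball is convex.
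The state $(V,\eta[b,t])$ has law~$\mu$.
If $\sigma(V,\eta[b,t])<c/t$, then by Lemma~\ref{lem32} it is a forward twin of $(V,\omega')$.
In that case \eqref{eq3.4}, the coherence of $f_t$ and \eqref{eq3.3} give, almost surely on $G_t$,
\[
f^*(\eta[0,0]+z)=f_t^*(\eta[b,t]+z')=f_t^*(\eta[b,t])=f^*(\eta[0,0]).
\]
Hence
\[
\Pp\bigl(N_z\cap\{f^*(\eta[0,0]+z)\ne f^*(\eta[0,0])\}\bigr)\le\Pp(N_z\setminus G_t)+\mu(\sigma\ge c/t).
\]
The right side tends to $0$ with $t$, so the left side is~$0$.

The event that $\eta$ has no atom in the ball $|y|\le R$ at time $0$ has positive probability, and is independent of $\eta[0,0]$.
We conclude that for almost every $z=(q,v)$, we have $f^*(\omega+z)=f^*(\omega)$
for almost every $\omega$ that has no atom within distance $|q|$ of the origin.
By \eqref{eq2.1}, this says that almost surely the removal of the nearest atom does not change~$f^*$.

\step7
By (M2), we may repeat the removal any finite number of times.
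Almost surely there are only finitely many atoms with $|q|\le r$, and their distances are distinct.
So for every $r$,
\[
f^*(\omega)=f^*(\omega\cap\{|q|>r\})
\quad\text{almost surely.}
\]
By Kolmogorov's zero-one law, $f^*$ is almost surely constant.
In view of Step~1, Theorem~\ref{thm1} follows.

\begin{proof}[Proof of Theorem~\ref{thm2}]
The map $S_1$ is mixing.
For $F\in L^2(\mu)$, the set of functions $F\circ S_s$, $0\le s\le1$, is compact in $L^2(\mu)$, so the flow is mixing too.
This gives the decay of the velocity correlation.
It also gives the first assertion, on approximating $h$ in $L^1(\mu)$ by bounded functions.
The last assertion is Birkhoff's theorem applied to~$V$.
\end{proof}

\section{Proof of Lemmas \ref{lem21}, \ref{lem33} and~\ref{lem34}}\label{sec4}

\begin{proof}[Proof of Lemma~\ref{lem21}]
Keep only the atoms in the cube $[-L,L)^d$, and let the system move on the torus $\Rr^d/2L\Zz^d$.
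For a fixed number of atoms and fixed energy, this is a billiard in a compact domain with piecewise smooth boundary.
Almost every one of its trajectories is defined for all time, with only simple non-tangential collisions, finitely many in finite time,
and Liouville measure is preserved \cite[Chapter~6]{CFS}.
Hence the restriction of $\mu$ to the cube is invariant for the periodic motion seen from the molecule.

Fix $T,K>0$ and $r>R$.
By this invariance and Markov's inequality, the periodic molecule travels a distance less than $K$ during $[-T,T]$
with probability at least $1-CT/K$, where $C$ depends only on $d$ and~$M$.

Let $D$ be the ball $|y|\le K+r$, and let $\omega_0$ be the almost surely finite set of atoms whose lines visit $D$ during $[-T,T]$.
With probability tending to $1$ as $L\to\infty$, three things hold.
All of $\omega_0$ starts in the cube.
No atom of the cube is fast enough to reach another periodic copy of $D$ in time~$T$.
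The total energy of $\omega_0$ and the molecule is too small for any atom of $\omega_0$ to do so after collisions.

When all these events occur, the periodic path of the molecule on $[-T,T]$ is also its path in the infinite system, and the $r$-views agree.
Letting $L\to\infty$ and then $K\to\infty$, we see that the infinite motion exists almost surely, and that the law of every $r$-view is the same at all times.
So $\mu$ is invariant.

Finally, Birkhoff's theorem applied to $|V|$ shows that almost surely $|Q(t)|/|t|$ is bounded for $|t|\ge1$.
For $|t|\le1$ it is bounded because there are only finitely many collisions.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem33}]
Take $\tau<\eps/(1+|u|)$, and let $\Lambda$ be a large parameter.

Suppose first that $d\ge2$.
One atom is enough.
Let $n=-u/|u|$, and let $w$ be a vector of length $\Lambda$ perpendicular to~$u$.
Let the atom reach the point $Rn$ at time $\tau/2$ with velocity
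\begin{equation}\label{eq4.1}
v=\frac{M+1}{2}\,u+w.
\end{equation}
By \eqref{eq1.1}, the molecule acquires velocity $u$, and the atom leaves with velocity $(1-M)u/2+w$.
At every time $t\ne\tau/2$, the position of the atom relative to the molecule has component
\begin{equation}\label{eq4.2}
R+\frac{M+1}{2}\,|u|\,|t-\tau/2|>R
\end{equation}
along $n$, so there is no other contact.
Conditions (i) and (ii) follow.
As $\Lambda\to\infty$, the radial velocity is asymptotic to $-\Lambda$ at time $0$ and to $\Lambda$ at time~$\tau$.
This gives~(iii).

Suppose next that $d=1$ and $M>1$.
With $\gamma=(M-1)/(M+1)\in(0,1)$, the law \eqref{eq1.1} reads
\[
V'=\gamma V+(1-\gamma)v,
\qquad
v'=(1+\gamma)V-\gamma v.
\]
Let a first atom strike from the left at time $\tau/2$ with velocity~$\Lambda$.
It rebounds with velocity $-\gamma\Lambda$, and the molecule acquires velocity $(1-\gamma)\Lambda$.
At time $\tau/2+\Lambda^{-2}$, let a second atom strike from the right with velocity $-\gamma\Lambda+u/(1-\gamma)$.
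The molecule then has velocity exactly $u$, and this atom rebounds with velocity $\Lambda-\gamma u/(1-\gamma)$.
Between the two collisions the molecule moves less than $1/\Lambda$.
For large $\Lambda$ there is no further contact, and (i)--(iii) hold.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem34}]
Put $n=q/|q|$, $D=|q|-R$ and $s=t-t^2$, and take $W=v+(D/s)n$.
The relative motion is along $n$, and the only contact is a head-on collision at time~$s$.
By \eqref{eq1.1}, the radial velocity of the atom at time $t$ is
\[
v\cdot n+\frac{2M}{M+1}\cdot\frac{D}{s}.
\]
Up to time $s$, the center of the molecule stays within $D+t|v|$ of the origin.
In the remaining time $t^2$ its speed is $O(1/t)$, so it moves a further distance $O(t)$.
Thus $W$ has the required properties if $c=c(z)$ is small enough and $t$ is small.
These properties are open in~$W$.
\end{proof}

\section{Dimension three and higher}\label{sec5}

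In this section we prove Theorem~\ref{thm3}.
The idea is to join the past of one system to the future of an independent one by two kicks.
This is possible when $d\ge3$ because few lines pass near both the past and the future of the molecule.

We use three published results.

(B1) If a stationary sequence is mixing in the ergodic-theoretic sense, and its coefficient of absolute regularity satisfies $\beta(n)<1$ for some $n$,
then $\beta(n)\to0$.
This is due to Berbee \cite{Berbee}; see also \cite[Section~4]{Bradley}.

(B2) Let $\eta$ and $\eta'$ be independent Poisson processes with the same intensity.
Let $Z=Z(\eta)$ be a measurable random set, almost surely containing finitely many points of $\eta$,
which is unchanged when $\eta$ is altered outside~$Z$.
Then $(\eta\cap Z)\cup(\eta'\setminus Z)$ has the same law as~$\eta$.
This is the Markov property at a stopping set; see \cite[Appendix~A]{LPY}.

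(B3) A finite-valued stationary sequence with $\beta(n)\to0$ is isomorphic to a Bernoulli shift \cite{FO}.
An automorphism generated by an increasing sequence of Bernoulli factors is Bernoulli \cite{Ornstein}.

\step1
Fix $r>R$.
The records of the $r$-view over successive unit time intervals form a stationary sequence, which is mixing by Theorem~\ref{thm1}.
By (B1), to prove that $\beta_r(g)\to0$ it suffices to find one integer $g$ with $\beta_r(g)<1$.

Let $L\ge1$ and $g\ge2L+2$ be integers, to be chosen later.
Take independent copies $V^-,V^+$ of $V$ and $\eta^-,\eta^+$ of~$\eta$.
Independently, choose $s_1$, $s_2$ and $W$ uniformly from $(0,1)$, from $(g-1,g)$, and from the ball $|W|<1/g$ respectively.

The \textit{bridge} is the path that starts from the origin at time $0$ and has velocity $V^-$ until time $s_1$, then velocity $W$ until time $s_2$,
and then velocity $V^+$ until time~$g$.
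Let $b$ be its endpoint.
If $|V^-|,|V^+|\le1$, then the bridge stays within distance $3$ of the origin.

Since $b$ is independent of $\eta^+$, the states
\[
x^-=(V^-,\eta^-[0,0])
\quad\text{and}\quad
x^+=(V^+,\eta^+[b,g])
\]
are independent, and each has law~$\mu$.
Run $x^-$ backward from the origin at time $0$, and run $x^+$ forward from the point $b$ at time~$g$.
Let $Z^-$ be the set of lines that come within distance $r$ of the center of the first molecule at some time $t\le0$.
Define $Z^+$ in the same way from the second molecule and times $t\ge g$.

An atom follows its line until it first meets the molecule.
Hence altering $\eta^\pm$ outside $Z^\pm$ changes neither $Z^\pm$ nor the corresponding record of $r$-views.

\step2
For a time interval $I$, let $B(I)$ be the set of lines that visit the ball $|y|\le r+3$ during~$I$, and write $B=B([0,g])$.
Let $G$ be the event that $|V^-|,|V^+|\le1$ and
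\begin{equation}\label{eq5.1}
\eta^-\cap Z^-\cap B=\eta^+\cap Z^+\cap B=(\eta^-\cup\eta^+)\cap Z^-\cap Z^+=\emptyset.
\end{equation}
We prove the following lemma in Section~\ref{sec6}, and fix $L$ and $g$ accordingly.

\begin{lemma}\label{lem51}
If $d\ge3$, then $L$ and $g$ can be chosen so that $\Pp(G)>0$.
\end{lemma}

\step3
We now assemble a single gas.
Put
\[
\eta=(\eta^-\cap Z^-)\cup(\eta^+\setminus Z^-).
\]
We claim that, given $V^-$, this is a Poisson process with intensity~$\nu$.
Let $Z_T^-$ be defined like $Z^-$, but using only the times in $[-T,0]$, and stopping the motion if it becomes singular.
Then (B2) applies to~$Z_T^-$.
As $T\to\infty$, the resulting Poisson processes eventually agree with $\eta$ on every set of finite $\nu$-measure, and the claim follows.
It follows also that $\eta$ is independent of $(V^-,V^+,s_1,s_2,W)$.

On the event $G$, by \eqref{eq5.1}, the gas $\eta\setminus B$ agrees with $\eta^-$ on $Z^-$ and with $\eta^+$ on~$Z^+$.
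None of its lines touches a molecule that follows the bridge.

\step4
It remains to make the molecule follow the bridge.
At each time $s_i$, its velocity must jump from some value $U_i$ to $U_i+u_i$, where $u_i\ne0$ almost surely.
As in \eqref{eq4.1}, this is achieved by an atom that arrives at the relative position $-Ru_i/|u_i|$ with velocity
\[
U_i+\frac{M+1}{2}\,u_i+w_i,
\qquad
w_i\perp u_i.
\]
We take for $w_i$ the projection of a new, independent standard Gaussian vector onto the hyperplane perpendicular to~$u_i$.
Let $z_1$ and $z_2$ be the incoming lines of the two atoms.

Given the earlier part of the bridge, the triple $(s_i,u_i,w_i)$ and the line $z_i$ determine each other smoothly,
because the line enters the uniformly moving ball non-tangentially at a unique point.
Hence, given $V^-$, the pair $(z_1,z_2)$ has a density with respect to Lebesgue measure, and it is independent of~$\eta$.

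Join the past path of $x^-$, the bridge and the future path of $x^+$ into one path for the molecule.
Let $G'\subset G$ be the event that each of the two atoms touches this molecule only at its intended collision,
and is at distance more than $r$ from the center for all $t\le0$ and all $t\ge g$.

Near time $s_i$ there is no other contact, as in \eqref{eq4.2}.
The states $x^\pm$ are regular, so at any time $t$ the distance from the $i$-th atom to the center is at least
\[
(|w_i|-K)|t-s_i|-R,
\]
where $K$ is almost surely finite and does not depend on $w_1$ or~$w_2$.
Thus on $G$, the event $G'$ holds as soon as $|w_1|$ and $|w_2|$ are large enough.
Hence $\Pp(G')>0$.

\step5
On the event $G'$, consider the state
\[
x=(V^-,(\eta\setminus B)+z_1+z_2).
\]
Its record for $t\le0$ is the past record of $x^-$, and its record for $t\ge g$ is the future record of~$x^+$.
The set $B$ is fixed and has finite $\nu$-measure.
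So by (M1), (M2) and Step~4, the law of $x$ on $G'$ is absolutely continuous with respect to~$\mu$.

Suppose that $\beta_r(g)=1$.
Then some set $\mathcal C$ of pairs of records has measure $1$ for the joint law and measure $0$ for the product law.
By absolute continuity, the pair of records of $x$ lies in $\mathcal C$ almost surely on~$G'$.
By the independence of $x^-$ and $x^+$, it almost surely does not.
This contradicts $\Pp(G')>0$.
Hence $\beta_r(g)<1$, and the first assertion of Theorem~\ref{thm3} follows from Step~1.

The second assertion follows on applying (B3) to an increasing generating sequence of finite partitions, each determined by a view.

For the third, let $\mathcal F_g$ be the $\sigma$-algebra generated by the $r$-views at times $t\ge g$.
The first assertion implies that $\bigcap_g\mathcal F_g$ is trivial.
For any probability density $h$, the reverse martingale theorem then gives $\Ee(h\mid\mathcal F_g)\to1$ in $L^1(\mu)$.
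This is the stated convergence in total variation.

\section{Establishing Lemma~\ref{lem51}}\label{sec6}

We use a first moment argument, as is done for short chains in \cite{BCY}.
In this section, $C$ denotes constants that depend only on $d$, $M$, $R$, $\rho$ and~$r$.

\begin{lemma}\label{lem61}
Take any two balls of radius $r'=r+3$, any $a\in\Rr$ and any $\Delta\ge1$.
The lines that visit the first ball during $[a,a+1]$ and the second during $[a+\Delta,a+\Delta+1]$ form a set of $\nu$-measure at most $C\Delta^{-d}$.
\end{lemma}

\begin{proof}
Let $c_1$ and $c_2$ be the centers, and consider such lines with $j-1\le|v|<j$.
Their position at time $a$ is within $r'+j$ of $c_1$, and their position at time $a+\Delta$ is within $r'+j$ of~$c_2$.
So $v$ lies within $2(r'+j)/\Delta$ of $(c_2-c_1)/\Delta$.
Free motion preserves $\nu$, so the total measure is at most
\[
C\Delta^{-d}\sum_{j=1}^\infty(r'+j)^{2d}\ee^{-(j-1)^2/2}.
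\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem51}]
We first clear the two ends of the bridge.
Let $H$ be the event that $|V^-|,|V^+|\le1$ and
\[
\eta^-\cap B([0,L])=\eta^+\cap B([g-L,g])=\emptyset.
\]
Each of the two sets of lines has measure at most $CL$, so $\Pp(H)\ge\ee^{-CL}$.
Given $H$, the processes $\eta^-$ and $\eta^+$ are still independent Poisson processes, with intensities at most~$\nu$.

For integers $i\ge0$, let $\ell_i^-$ be the distance traveled by the molecule of $x^-$ during $[-i-1,-i]$,
and let $\ell_i^+$ be the distance traveled by the molecule of $x^+$ during $[g+i,g+i+1]$.
If $\ell$ is any one of these, then stationarity and Jensen's inequality give
\[
\Ee\,\ee^{M\ell^2/4}\le\Ee\,\ee^{M|V|^2/4}=2^{d/2}.
\]
Applying Jensen's inequality again, we obtain
\begin{equation}\label{eq6.1}
\Ee(\ell^2\mid H)\le\frac{4}{M}\log\frac{2^{d/2}}{\Pp(H)}\le CL.
\end{equation}

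The $r$-neighborhood of a curve of length $\ell$ is covered by at most $1+\ell$ balls of radius~$r'$.
So Lemma~\ref{lem61} gives
\begin{align*}
\nu(Z^-\cap B([L,g]))&\le C\sum_{i\ge0}\sum_{j\ge L}\frac{1+\ell_i^-}{(i+j)^d},
\\
\nu(Z^+\cap B([0,g-L]))&\le C\sum_{i\ge0}\sum_{j\ge L}\frac{1+\ell_i^+}{(i+j)^d},
\\
\nu(Z^-\cap Z^+)&\le C\sum_{i\ge0}\sum_{j\ge0}\frac{(1+\ell_i^-)(1+\ell_j^+)}{(g+i+j)^d}.
\end{align*}
Since $d\ge3$, it follows from \eqref{eq6.1} and the Cauchy--Schwarz inequality that the expectations of these three quantities, given $H$,
are at most $CL^{5/2-d}$, $CL^{5/2-d}$ and $CLg^{2-d}$ respectively.

We now pass from measures of sets of lines to numbers of atoms.
Adding to $\eta^\pm$ a line outside $Z^\pm$ does not change~$Z^\pm$.
Hence if $z\in Z^\pm(\eta^\pm+z)$, then already $z\in Z^\pm(\eta^\pm)$.
Moreover, $Z^-$ does not depend on $\eta^+$, and $Z^+$ does not depend on~$\eta^-$.
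We may therefore apply the Mecke formula to $\eta^-$ and to $\eta^+$, conditionally on $H$ and on all the other variables.
It shows that the expected number of atoms violating \eqref{eq5.1}, given $H$, is at most
\[
CL^{5/2-d}+CLg^{2-d}.
\]
Choose $L$ so that the first term is less than $1/4$, and then $g$ so that the second term is less than~$1/4$.
Then $\Pp(G\mid H)\ge1/2$, and so $\Pp(G)>0$.
\end{proof}

\end{document}
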